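\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\EE{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\def\Tcov{T_{\mathrm{cov}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Multiplicative chaos limit of the cover time on transitive graphs of critical diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the time at which simple random walk covers a vertex-transitive graph of bounded degree with $n$ vertices and diameter $D$. This time is known to have standard Gumbel fluctuations exactly when $D^2=o(n/\log n)$. We find all its limit laws in the critical case $D^2\asymp n/\log n$. Each is a Gumbel law shifted by the logarithm of the mass of a Gaussian multiplicative chaos on a flat torus of dimension at most two, and the chaos is always subcritical. Discrete tori of size $N\times N\times a\log N$ realise every subcritical parameter. This settles the boundary case of a theorem of Berestycki, Hermon and Teyssier (2022).
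\end{abstract}

\section{Introduction}

Belius \cite{Belius} proved that the cover time of a discrete torus with equal sides, in dimension at least three, has Gumbel fluctuations. Berestycki, Hermon and Teyssier \cite{BHT} found how far this law extends. On vertex-transitive graphs of bounded degree, with $n$ vertices and diameter $D$, the normalised cover time converges to the standard Gumbel law if and only if $D^2=o(n/\log n)$. This leaves the problem of what replaces the Gumbel law when $D^2\asymp n/\log n$. We state the answer first, and then compare it with earlier work.

Let $G$ run through a sequence of finite connected vertex-transitive graphs with $n\to\infty$ vertices. We assume that the degree $d$ and the diameter $D$ satisfy
\begin{equation}\label{e:assume}
 d\le\Delta,\qquad D^2\le An/\log n
\end{equation}
for some constants $\Delta$ and $A$. Let $(X_t)_{t\ge0}$ be simple random walk on $G$ with jump rate one. Its generator is $-L$, and $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$ are the eigenvalues of $L$. Under $\P$ the walk starts at a uniform vertex. The mean hitting time of a vertex is then
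\[
 \alpha=\sum_{j\ge1}1/\lambda_j .
\]
The cover time $\Tcov$ is the first time by which all vertices have been visited. Its law does not depend on the starting point.

Let $\T$ be a flat torus of dimension $0$, $1$ or $2$, with uniform probability measure $du$. Let $K(u,v)$ be the kernel, with respect to $du$, of the inverse of minus the Laplacian on functions of mean zero. Let $\varphi$ be the centred Gaussian field with covariance $K$, and write $\EE$ for its expectation. In dimension two,
\[
 K(u,v)=\gamma^2\log\frac1{|u-v|}+\text{a continuous function},\qquad
 \gamma^2=\frac{\mathrm{area}(\T)}{2\pi}.
\]
We call $\T$ \emph{admissible} if its dimension is at most one, or if its dimension is two and its area is less than $8\pi$, that is, $\gamma<2$. An admissible torus carries the Gaussian multiplicative chaos $M$, whose total mass is
\begin{equation}\label{e:Z}
 Z=M(\T)=\lim_{\epsilon\to0}\int_\T
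 \exp\big(\varphi_\epsilon(u)-\tfrac12\EE\varphi_\epsilon(u)^2\big)\,du .
\end{equation}
Here $\varphi_\epsilon$ is a mollification of $\varphi$. On a point $Z=1$. On a circle $\varphi$ is a multiple of a Brownian bridge minus its average.

\begin{theorem}\label{thm:main}
Assume \eqref{e:assume}, and assume that $\alpha\lambda_j/(2\log n)$ has a limit in $[0,\infty]$ for every $j$. Then the finite limits are, with multiplicity, the Laplace eigenvalues of an admissible torus $\T$, and for every $s\in\R$,
\begin{equation}\label{e:main}
 \P\big[\Tcov\le\alpha(\log n+s)\big]=\EE\big[\exp(-e^{-s}Z)\big]+o(1)
 \quad\text{as $n\to\infty$.}
\end{equation}
\end{theorem}

Thus $\Tcov/\alpha-\log n$ converges in law to the sum of $\log Z$ and an independent standard Gumbel variable. The assumption on the eigenvalues always holds along a subsequence, so \eqref{e:assume} alone implies tightness. The torus is unique, since a flat torus of dimension at most two is determined by its spectrum \cite{BGM}. When $\T$ is a point we recover the Gumbel law of \cite{BHT}.

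The basic example of critical diameter is the thin torus of Dembo, Ding, Miller and Peres \cite{DDMP}. Write $\Z_N=\Z/N\Z$, and let $g_3$ be the expected number of visits to the starting point by simple random walk on $\Z^3$.

\begin{theorem}\label{thm:thin}
(i) Let $G=\Z_N^2\times\Z_h$, where $h/\log N\to a\in(0,\infty)$. Then \eqref{e:main} holds with $\T$ the square torus for which
\[
 \gamma=\frac{2}{\sqrt{1+\pi ag_3/3}}.
\]
(ii) Every admissible torus arises in Theorem \ref{thm:main} for some sequence of graphs of degree six.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:thin} assuming Theorem \ref{thm:main}]
Take $G=(\Z^2/B_N\Z^2)\times\Z_h$, where $h\sim a\log N$ and the integer matrices $B_N$ satisfy $B_N/N\to B$ with $\det B=1$. The eigenvalues are $\lambda(\xi)=\frac13\sum_{i=1}^3(1-\cos\xi_i)$, with $\xi\in(-\pi,\pi]^3$ in the dual group. The frequencies with $\xi_3=0$ contribute $(3/\pi+o(1))N^2\log N$ to $\alpha$. The others contribute $n$ times a Riemann sum for $g_3=(2\pi)^{-3}\int d\xi/\lambda(\xi)$. This sum converges by dominated convergence, as the mesh is $O(1/h)$ and $|\xi|\ge2\pi/h$. So $\alpha\sim(ag_3+3/\pi)N^2\log N$.

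Since $\log n\sim2\log N$ and $\lambda(\xi)\sim|\xi|^2/6$ near $0$, the limit spectrum is that of $\R^2/\ell B\Z^2$, where
\[
 \ell^2=\frac{24}{ag_3+3/\pi}=\frac{8\pi}{1+\pi ag_3/3}.
\]
This proves (i) and gives all admissible tori of dimension two. For $\Z_N\times\Z_h^2$ with $h^2\sim aN\log N$, the same computation gives $\alpha\sim g_3n$ and a circle of length $(24/(ag_3))^{1/2}$. Finally, $\Z_N^3$ gives a point.
\end{proof}

The cover time of the thin torus was found to first order in \cite{DDMP}. To our knowledge no limit law was known for any graph with $D^2\asymp n/\log n$. In two dimensions, randomly shifted Gumbel limits were recently proved by Zhou \cite{Zhou} for the discrete torus, and by Dembo, Rosen and Zeitouni \cite{DRZ} for Brownian motion. There the chaos is critical. Theorem \ref{thm:thin} joins this case ($a\to0$, $\gamma\to2$) to that of Belius ($a\to\infty$, $\gamma\to0$); we do not use the two-dimensional results.

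A subcritical shift is the natural guess, and we make no claim to the prediction. Such a chaos describes the points avoided by a planar walk at a fraction of its cover time \cite{AB}, and an analogous shift occurs in two-speed branching Brownian motion \cite{BH}. Tori are also known to be the metric scaling limits of transitive graphs of large diameter \cite{BFT}.

One argument in the proof comes from J\'arai and Sun \cite{JS}, who project onto a torus a walk stopped on leaving a large box. They cut the walk into stretches that are long enough to mix but unlikely to hit a given finite set, and they separate the hitting of the set from the macroscopic motion. The set is then avoided with probability $\EE\exp(-\text{level}\times\text{capacity})$, where the level is random and is set by the macroscopic motion.

Formula \eqref{e:main} has this form for the same reason. Here the macroscopic variables are the occupation times of large regions, and the level is the random field $\log n+s-\varphi$. We use their stretch argument for the removal of the last points (Proposition \ref{prop:last}). Before that stage the level is needed with relative error $o(1/\log n)$. We obtain this by a second order eigenvalue computation (Proposition \ref{prop:avoid}), in the tradition of \cite{AldousBrown,BHT}.

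Two further difficulties arise. For $\gamma\ge\sqrt2$ the second moment of $Z$ is infinite. We therefore truncate, in the manner of \cite{Berestycki}, and identify the limit through Cameron--Martin shifts, an idea that goes back to \cite{Shamov}. Also, subcriticality depends on the exact constant in the heat kernel over almost all scales. We extract it from the structure theory of Tessera and Tointon \cite{TT1,TT2}.

\emph{Possible generalisations.} Neither of the following is proved here.\\
(1) We expect the positions of the last points to converge to a Cox process directed by $M$.\\
(2) For $\Z_N^2\times\Z_h$ with $h=o(\log N)$, which violates \eqref{e:assume}, we expect a critical chaos and a smaller centring.

\emph{A note on constants.} The letters $c$ and $C$ stand for positive constants whose value may vary. They may depend on $\Delta$, $A$ and on parameters declared fixed, while $c_0$ and $c_1$ keep their values. All statements are for large $n$.

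Section \ref{sec:prelim} sets up notation and states four key propositions. Section \ref{sec:main} deduces Theorem \ref{thm:main} from them, and Section \ref{sec:proofs} proves them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some notation}

For functions on $G$ let $\ip f{f'}=n^{-1}\sum_xf(x)\overline{f'(x)}$, with norm $\|\cdot\|$. A kernel $k$ acts by $kf(x)=n^{-1}\sum_yk(x,y)f(y)$. The Dirichlet form is
\[
 \cE(f)=\ip{Lf}f=\frac1{2dn}\sum_x\sum_{y\sim x}|f(x)-f(y)|^2 .
\]
We also use the following.
\begin{itemize}
\item $o$ is a fixed vertex, $B(\rho)$ is the closed ball of radius $\rho$ around it, and $\Gamma$ is the automorphism group of $G$.
\item $p_t(x,y)$ is the transition probability, $P_t=e^{-tL}$, and $\delta_x=n\mathbf 1_{\{x\}}$.
\item $g_r(x,y)=\int_r^\infty(np_t(x,y)-1)\,dt$, $g=g_0$ and $\alpha_r=g_r(x,x)=\sum_{j\ge1}e^{-r\lambda_j}/\lambda_j$.
\item $\kappa=1/\log n$, $\tau=\kappa\alpha$ and $K_n=2g/\tau$.
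\item $t_s=\alpha(\log n+s)$, and $U_s$ is the set of vertices not visited by time $t_s$.
\item $T_S$ is the hitting time of $S$, and $\P_z$ is the law of the walk started at $z$.
\end{itemize}
The spectral theorem and transitivity give $|g_r(x,y)|\le\alpha_r$ and $Lg(x,\cdot)=\delta_x-1$. By Cauchy--Schwarz, for any functions $\nu$ and $f$,
\begin{equation}\label{e:CS}
 |\ip\nu{f-\ip f1}|^2\le\cE(f)\,\ip\nu{g\nu}.
\end{equation}

\subsection{Some auxiliary results}

We use two results on the geometry of transitive graphs.

\begin{theorem}[Tessera and Tointon]\label{thm:TT}
Let $G$ be a finite connected vertex-transitive graph of degree at most $\Delta$.\\
(i) \cite{TT2} If $n\ge D^2$, then $|B(\rho)|\ge c\min\{\rho^3,n\rho^2/D^2\}$ for $0<\rho\le D$.\\
(ii) \cite{TT1} For each $\eps\in(0,1)$ there is $C_\eps$ with the following property. If $D\ge\max\{n^{1/3},C_\eps\}$, then $\Gamma$ has normal subgroups $H\le\Gamma_0$ such that the orbits of $H$ have diameter at most $D^\eps$, the index of $\Gamma_0$ is at most $C_\eps$, and $\Gamma_0/H$ is nilpotent of step at most $C_\eps$. Moreover, the vertex stabilisers of $\Gamma/H$ acting on the quotient graph $G/H$ have at most $C_\eps$ elements.
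\end{theorem}

On an admissible torus, with a smooth non-negative mollifier, the limit \eqref{e:Z} holds in $L^1$. Along a suitable sequence $\epsilon_i\to0$ the approximating measures converge weakly to $M$ almost surely. Writing $K_u=K(u,\cdot)$, for measurable $F\ge0$ we have the Cameron--Martin formula
\begin{equation}\label{e:CM1}
 \EE\int F(\varphi,u)\,M(du)=\int\EE F(\varphi+K_u,u)\,du ;
\end{equation}
see \cite{Berestycki,BP}. Define $Z(\cdot)$ on all distributions as the lower limit in \eqref{e:Z} along $\epsilon_i$. Since $K_u$ is an increasing limit of continuous functions, $Z(\varphi+K_u)\ge\int e^{K(u,v)}M(dv)$ almost surely. Two applications of \eqref{e:CM1} therefore give
\begin{equation}\label{e:CM2}
 \EE[Z^2F(\varphi)]\ge\iint e^{K(u,v)}\,\EE F(\varphi+K_u+K_v)\,du\,dv .
\end{equation}

The next lemma is the spectral embedding argument of Lyons and Oveis Gharan \cite{LO}.

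\begin{lemma}\label{lem:embed}
Let $W\ne\{0\}$ be a $\Gamma$-invariant space spanned by eigenfunctions with eigenvalues at most $\lambda$, and put $\rho=(2d\lambda)^{-1/2}$. Then $\dim W\le4n/|B(\rho)|$. If all functions in $W$ sum to zero over a non-empty subset of $B(R)$, then $\rho<R$.
\end{lemma}

\begin{proof}
Let $F=(\phi_1,\dots,\phi_k)$ list an orthonormal eigenbasis of $W$. The kernel $q(x,y)=\sum_i\phi_i(x)\overline{\phi_i(y)}$ is $\Gamma$-invariant. Hence $q(x,x)=k$ and $\sum_{y\sim x}|F(x)-F(y)|^2\le2d\lambda k$ for all $x$. For $y\in B(\rho)$ this gives $|F(o)-F(y)|^2\le k$, so $\operatorname{Re}q(o,y)\ge k/2$. The second claim follows at once. The first follows from $\sum_y|q(o,y)|^2=nk$.
\end{proof}

\begin{lemma}\label{lem:apriori}
There is $c_0\in(0,1)$ such that the following hold.\\
(i) $n/2\le\alpha\le Cn$ and $\lambda_1\ge c/\tau$. At most $C(n\lambda^{3/2}+\tau\lambda)$ eigenvalues lie in $(0,\lambda]$.\\
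(ii) $\alpha_1\le(1-c_0)\alpha$, and $g(x,y)\le(1-c_0)\alpha$ for $x\ne y$.\\
(iii) $\|K_n(x,\cdot)\|\le C$, and $\sum_{j:\,\tau\lambda_j\ge R}(\tau\lambda_j)^{-2}\le CR^{-1/2}$ for $R\ge1$.\\
(iv) $|np_t(x,y)-1|\le Ce^{-ct/\tau}$ for $t\ge\tau$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:embed} and Theorem \ref{thm:TT}(i), $\lambda_1\ge c/D^2$, and at most $C(n\lambda^{3/2}+D^2\lambda)$ eigenvalues lie in $(0,\lambda]$. Integration by parts gives $\alpha\le C(n+D^2\log n)\le Cn$. Since $p_t(x,x)\ge e^{-t}$, we have $\alpha-\alpha_1\ge n/2$. In particular $D^2\le C\tau$. Next, \eqref{e:CS} with $\nu=\delta_x-\delta_y$ and $f=\mathbf 1_{\{x\}}$ gives $\alpha-g(x,y)\ge n/2$. This proves (i) and (ii).

By (i), the sum in (iii) is at most $C(n\tau^{-3/2}R^{-1/2}+R^{-1})$ for every $R>0$. By transitivity $\|K_n(x,\cdot)\|^2=4\sum_{j\ge1}(\tau\lambda_j)^{-2}$, so (iii) follows. Finally, the left side of (iv) is at most $\sum_{j\ge1}e^{-t\lambda_j}\le e^{-(t-\tau)\lambda_1}\sum_{j\ge1}(\tau\lambda_j)^{-2}$.
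\end{proof}

From now on $\eps=c_0/10$. We need two more standard tools. The first is Temple's inequality. The second is the non-asymptotic Donsker--Varadhan bound; compare \cite{Wu}.

\begin{lemma}\label{lem:Temple}
Let $\cH$ be a self-adjoint operator in finite dimension, $f$ a unit vector and $\mu=\ip{\cH f}f$. Suppose that all eigenvalues but the lowest, counted with multiplicity, are at least $\mu+\beta$, where $\beta>0$. Suppose also that $\|(\cH-b)f\|\le\zeta$ for some $b\in\R$. Then the lowest eigenvalue $\lambda$ lies in $[\mu-\zeta^2/\beta,\mu]$, and it has a unit eigenvector within $2\zeta/\beta$ of $f$.
\end{lemma}

\begin{proof}
The norm of $(\cH-b)f$ is least at $b=\mu$. The operator $(\cH-\lambda)(\cH-\mu-\beta)$ is non-negative, and testing it on $f$ gives $\beta(\mu-\lambda)\le\zeta^2$. The part of $f$ orthogonal to the lowest eigenvector has norm at most $\zeta/\beta$.
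\end{proof}

\begin{lemma}\label{lem:DV}
Let $S\subset G$, $w:G\to\R$ and $b\in\R$. Let $I$ be the infimum of $\cE(f)$ over all $f\ge0$ with $f|_S=0$, $\|f\|=1$ and $\ip w{f^2}\ge b$. Then
\[
 \P\Big[T_S>t,\ \frac1t\int_0^tw(X_r)\,dr\ge b\Big]\le e^{-tI}.
\]
\end{lemma}

\begin{proof}
For $\beta\ge0$, Markov's inequality and the Feynman--Kac formula bound the probability by
$\exp(-t\min_f\{\cE(f)-\beta(\ip w{f^2}-b)\})$. The minimum is over $f\ge0$ with $f|_S=0$ and $\|f\|=1$. The expression in braces is affine in $\beta$. It is convex and continuous in $f^2$, which ranges over a simplex. Optimise in $\beta$ and apply the minimax theorem.
\end{proof}

\subsection{Key propositions}

The first proposition produces the torus. Its last part says that the Green's function grows logarithmically, with a single subcritical slope, over almost all scales.

\begin{proposition}\label{prop:structure}
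Every subsequence has a further subsequence along which there are an admissible torus $\T$ and maps $\Theta:G\to\T$ with the following properties.\\
(i) $\tau\lambda_j/2$ converges to the $j$-th Laplace eigenvalue of $\T$. If $\T$ is a point, it tends to infinity for $j\ge1$.\\
(ii) For independent uniform $x,y\in G$, the triple $(\Theta x,\Theta y,K_n(x,y))$ converges in law to $(u,v,K(u,v))$, with $u,v$ independent and uniform on $\T$.\\
(iii) If $V$ is a trigonometric polynomial of mean zero on $\T$, then $V\circ\Theta$ has mean zero for large $n$, and $K_n(V\circ\Theta)-(KV)\circ\Theta\to0$ uniformly.\\
(iv) For some $\theta=\theta(n)\in[0,1-c_0/2]$,
\begin{equation}\label{e:log}
 \alpha_r=\theta\tau\log(\tau/r)+O(\tau),\qquad n^{3\eps}\le r\le3\tau .
\end{equation}
\end{proposition}

The remaining propositions are stated along such a subsequence. Put $r_j=\tau e^{-j}$ for $j\ge0$. Call distinct vertices $x,y$ \emph{$j$-close} if $\int_0^{r_j}np_t(x,y)\,dt>\tau$. Summing over $y$ shows that at most $ne^{-j}$ vertices are $j$-close to $x$. For distinct $x,y$ that are not $j$-close,
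\begin{equation}\label{e:notclose}
 |g(x,y)-g_{r_j}(x,y)|\le\tau .
\end{equation}
A set is \emph{$m$-separated} if no two of its points are $m$-close. By \eqref{e:log} and \eqref{e:notclose}, for each $m$ there is a constant $A_m$ such that $|K_n(x,y)|\le A_m$ for distinct points of an $m$-separated set.

The second proposition gives the joint law of the macroscopic occupation times and the event that a finite set is avoided. For $V:G\to\R$ put
\[
 \Phi_s(V)=-\frac1\alpha\int_0^{t_s}V(X_r)\,dr .
\]

\begin{proposition}\label{prop:avoid}
Fix $k\ge0$, $m$ and $R$. Uniformly over $|s|\le R$, over $m$-separated sets $S$ of size $k$, and over $V$ of mean zero with $\|V\|_\infty\le R$,
\[
 \E\big[e^{\Phi_s(V)};\,S\subset U_s\big]=(1+o(1))\Big(\frac{e^{-s}}n\Big)^ke^{\Xi},
\]
where
\[
 \Xi=\tfrac12\ip V{K_nV}+\sum_{x\in S}K_nV(x)+\tfrac12\sum_{x,y\in S,\ x\ne y}K_n(x,y).
\]
\end{proposition}

Close pairs of uncovered points can dominate the second moment of $|U_s|$. The third proposition shows that they are nevertheless rare.

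\begin{proposition}\label{prop:close}
Fix $s$. There are $c$ and $C$, independent of $m$, such that
\[
 \P\big[x\in U_s,\text{ and some $y\in U_s$ is $m$-close to $x$}\big]\le\frac Cn\big(e^{-cm}+n^{-c}\big).
\]
\end{proposition}

The fourth says that separated points are hit at asymptotically independent exponential times. Let $b_0=\tau(\log n)^{1/4}$.

\begin{proposition}\label{prop:last}
Fix $k$, $m$ and $a>0$. Uniformly over $z\in G$ and $m$-separated sets $S$ of size $k$,
\[
 \P_z\big[X_t\notin S\text{ for }b_0\le t\le a\alpha\big]=e^{-ka}+o(1).
\]
\end{proposition}

\section{Proof of the main theorem assuming the key propositions}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:structure}--\ref{prop:last}]
The limit spectrum determines $\T$. So it suffices to prove \eqref{e:main} along a subsequence as in Proposition \ref{prop:structure}.

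Fix $s'<s$, and write $U=U_{s'}$ and $Y=|U|$. Let $Y_m$ be the number of ordered pairs of distinct points of $U$ that are not $m$-close. Let $(V_i)$ be the real Fourier basis of the functions of mean zero on $\T$. We identify a field on $\T$ with its sequence of coefficients, and put $\Phi=(\Phi_{s'}(V_i\circ\Theta))_i$.

Let $S$ be $m$-separated with $|S|\le2$, and let $V$ be a finite real combination of the $V_i$. By Propositions \ref{prop:structure} and \ref{prop:avoid},
\[
 \E\big[e^{\Phi_{s'}(V\circ\Theta)}\,\big|\,S\subset U\big]
 =\exp\Big(\tfrac12\int V\,KV\,du+\sum_{x\in S}KV(\Theta x)\Big)+o(1).
\]
The main term is the Laplace transform of $\varphi+\sum_{x\in S}K_{\Theta x}$. Let $F\ge0$ be a bounded continuous function of finitely many coefficients. Since $\T$ is compact, the continuity theorem gives, uniformly in $S$,
\begin{equation}\label{e:tilt}
 \E[F(\Phi)\mid S\subset U]=\EE F\Big(\varphi+\sum_{x\in S}K_{\Theta x}\Big)+o(1).
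\end{equation}
With $S=\emptyset$ this says that $\Phi$ converges in law to $\varphi$. Proposition \ref{prop:avoid} with $V=0$ shows that $\E Y$ and each $\E Y_m$ are bounded. Hence $(\Phi,Y,(Y_m))$ is tight. Let $(\varphi,Y^*,(Y_m^*))$ be any subsequential limit.

\emph{The first conditional moment.} Let $Y'$ count the points of $U$ that are $m$-close to another point of $U$. Proposition \ref{prop:close} gives $\limsup\E Y'\le Ce^{-cm}$. Also $(Y-Y')(Y-Y'-1)\le Y_m$, so $Y-Y'$ is bounded in $L^2$. As $m$ is arbitrary, $Y$ is uniformly integrable. We sum \eqref{e:tilt} over singletons, with weights $\P[x\in U]=(1+o(1))e^{-s'}/n$, and use \eqref{e:CM1}:
\[
 \EE[Y^*F(\varphi)]=e^{-s'}\int\EE F(\varphi+K_u)\,du=e^{-s'}\EE[ZF(\varphi)].
\]
Therefore
\begin{equation}\label{e:first}
 \EE[Y^*\mid\varphi]=e^{-s'}Z .
\end{equation}

\emph{The second conditional moment.} We now sum \eqref{e:tilt} over $m$-separated pairs, with the weights given by Proposition \ref{prop:avoid}. Fatou's lemma and Proposition \ref{prop:structure}(ii) yield
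\[
 \EE[Y_m^*F(\varphi)]\le e^{-2s'}\iint e^{\min\{K(u,v),A_m\}}\,\EE F(\varphi+K_u+K_v)\,du\,dv .
\]
Both sides are integrals of $F$ against finite measures. So the inequality extends to all measurable $F\ge0$, and \eqref{e:CM2} gives $\EE[Y_m^*\mid\varphi]\le e^{-2s'}Z^2$. We have $Y_m=Y(Y-1)$ unless $Y'\ge1$. Hence $Y_m^*$ increases to $Y^*(Y^*-1)$ as $m\to\infty$, and $\EE[Y^*(Y^*-1)\mid\varphi]\le e^{-2s'}Z^2$. Together with \eqref{e:first}, this shows that the conditional variance of $e^{s'}Y^*$ is at most $e^{s'}Z$. Thus
\begin{equation}\label{e:LLN}
 \EE\big[(e^{s'}Y^*-Z)^2\big]\le e^{s'} .
\end{equation}

\emph{Removing the last points.} By Proposition \ref{prop:avoid}, the expected number of points of $U$ visited during $[t_{s'},t_{s'}+b_0]$ is $e^{-s'}-e^{-s'-b_0/\alpha}+o(1)=o(1)$. Outside an event of probability $C/k+Ce^{-cm}+o(1)$, the set $U$ is $m$-separated and has at most $k$ points. We apply the Markov property at time $t_{s'}$, Proposition \ref{prop:last} to each subset of $U$, and inclusion--exclusion. Letting $k,m\to\infty$ after $n$, we get
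\[
 \P[\Tcov\le t_s]=\E\big[(1-p)^Y\big]+o(1),\qquad p=e^{s'-s}.
\]
Now $|(1-p)^{Y^*}-e^{-pY^*}|\le p^2Y^*$. The bounds \eqref{e:first} and \eqref{e:LLN} hold for every subsequential limit, so
\[
 \limsup_{n\to\infty}\big|\P[\Tcov\le t_s]-\EE\exp(-e^{-s}Z)\big|\le e^{s'-2s}+e^{s'/2-s}.
\]
Letting $s'\to-\infty$ gives \eqref{e:main}.
\end{proof}

\section{Proofs of the key propositions}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:structure}}

\subsubsection{The bottom of the spectrum}

We show that the small eigenvalues come from a lattice of rank at most two, apart from a remainder that is no denser than the spectrum of a three-dimensional torus.

\begin{lemma}\label{lem:lattice}
There are a constant $c_1$, a Euclidean lattice $\Lambda=\Lambda(G)$ of rank at most two, and a homomorphism $\omega\mapsto e_\omega$ from $\Lambda$ to the functions of modulus one on $G$, such that the following hold.\\
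(i) There are orthonormal eigenfunctions $\psi_\omega$, indexed by the $\omega\in\Lambda$ with $|\omega|\le c_1$, whose eigenvalues $\lambda(\omega)$ lie in $[|\omega|^2/2,2|\omega|^2]$, and
\begin{equation}\label{e:Bloch}
 \lambda(\omega)=|\omega|^2+O(|\omega|^4),\qquad\|\psi_\omega-e_\omega\|_\infty\le C|\omega|^2 .
\end{equation}
If $0<|\omega|\le c_1$, then $e_\omega$ has mean zero.\\
(ii) For $\lambda\le n^{-2\eps}$, at most $Cn\lambda^{3/2}$ of the remaining eigenvalues lie in $[0,\lambda]$.
\end{lemma}

\begin{proof}
If $D<n^{1/3}$, then Theorem \ref{thm:TT}(i) gives $|B(\rho)|\ge c\rho^3$ for $\rho\le D$. By Lemma \ref{lem:embed} we may take $\Lambda=\{0\}$.

Otherwise, take $H\le\Gamma_0$ from Theorem \ref{thm:TT}(ii). For a one-dimensional character $\chi$ of $\Gamma_0$, let
\[
 W_\chi=\{f:f\circ\xi=\chi(\xi)f\text{ for all }\xi\in\Gamma_0\}.
\]
These spaces are orthogonal and $L$-invariant. Their sum $W$ consists of the functions invariant under $[\Gamma_0,\Gamma_0]$. This subgroup is normal in $\Gamma$, so $W$ and $W^\perp$ are $\Gamma$-invariant. The group $\Gamma_0$ has at most $C$ orbits, all of equal size, and each vertex is within distance $C$ of each orbit.

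\emph{Step 1. The space $W^\perp$.} Let $\cN=\Gamma_0/H$, and let $\bar o$ be the image of $o$ in $G/H$. Every vertex of $G/H$ is within distance $C$ of $\cN\bar o$. Hence $\cN$ is generated by its elements that move $\bar o$ by at most $2C+1$. There are boundedly many of these, because degrees and stabilisers are bounded.

Let $\cN=\cN_1\ge\cN_2\ge\cdots$ be the lower central series. The abelian group $\cN_i/\cN_{i+1}$ is generated by the iterated commutators of weight $i$ in the generators. These are bounded in number and in length. Let $q$ be the largest order in $\cN_i/\cN_{i+1}$ of such a commutator, over all $i\ge2$. Then every element of $\cN_2$ is a word of length at most $Cq$. Paths in $G/H$ lift to $G$, so the preimage $\Gamma_1$ of $\cN_2$ satisfies
\begin{equation}\label{e:orbit}
 \Gamma_1o\subset B(Cq+D^\eps).
\end{equation}

Take a commutator $z=[a,b]$ that has order $q$ in $\cN_i/\cN_{i+1}$, with $a$ and $b$ of bounded length. Modulo $\cN_{i+1}$ the element $z$ is central, so
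\[
 [a^jb^kz^l,b]=z^j,\qquad[a,a^jb^kz^l]=z^k .
\]
Hence the elements $a^jb^kz^l$ with $0\le j,k,l<q$ are distinct. Since stabilisers are bounded, it follows that
\begin{equation}\label{e:cubic}
 |B(\rho)|\ge c\min\{\rho,q\}^3 .
\end{equation}

The indicator of $\Gamma_1o$ lies in $W$, so functions in $W^\perp$ sum to zero over this set. Suppose that $W^\perp$ has an eigenvalue in $[0,\lambda]$, where $\lambda\le n^{-2\eps}$. Put $\rho=(2d\lambda)^{-1/2}\ge cn^\eps$. Lemma \ref{lem:embed} and \eqref{e:orbit} give $\rho<Cq+D^\eps$. As $D\le\sqrt n$, this implies $\rho\le Cq$. By \eqref{e:cubic} and Lemma \ref{lem:embed}, the space $W^\perp$ has at most $Cn\lambda^{3/2}$ eigenvalues in $[0,\lambda]$.

\emph{Step 2. The space $W$.} This step is a finite version of the Bloch analysis in \cite{KS}. For $f\in W_\chi$, both $|f(x)|$ and $|f(x)-f(y)|$ are $\Gamma_0$-invariant. Therefore
\begin{equation}\label{e:sup}
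 \|f\|_\infty\le C\|f\|,\qquad\max_{x\sim y}|f(x)-f(y)|\le C\cE(f)^{1/2}.
\end{equation}
Let $W_1$ be the space for the trivial character. A function in $W_1$ takes all its values on $B(C)$. So by \eqref{e:sup} the non-zero eigenvalues on $W_1$ are at least $c$.

Let $\Omega$ be the space of real, antisymmetric, $\Gamma_0$-invariant functions $\omega$ on oriented edges with $\sum_{y\sim x}\omega(x,y)=0$ for all $x$. Put
\[
 |\omega|^2=\frac1{2dn}\sum_x\sum_{y\sim x}\omega(x,y)^2 .
\]
Then $\dim\Omega\le C$ and $\|\omega\|_\infty\le C|\omega|$. Let $\Lambda^+$ be the group of $\omega\in\Omega$ whose sum along every closed path lies in $2\pi\Z$. For $\omega\in\Lambda^+$ define $e_\omega(x)=\exp(i\sum\omega)$, where the sum is along any path from $o$ to $x$. Then $\chi_\omega(\xi)=e_\omega(\xi o)$ is a character of $\Gamma_0$, and $W_{\chi_\omega}=e_\omega W_1$.

On this space $L$ is unitarily equivalent to the operator
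\[
 L_\omega f(x)=f(x)-\frac1d\sum_{y\sim x}e^{i\omega(x,y)}f(y),\qquad f\in W_1 .
\]
We have $\|L_\omega-L\|\le C|\omega|$. So if $|\omega|\le2c_1$ and $c_1$ is small, all eigenvalues of $L_\omega$ but the lowest are at least $c$. Since $\omega$ sums to zero at each vertex,
\[
 L_\omega1=O(|\omega|^2),\qquad\ip{L_\omega1}1=|\omega|^2+O(|\omega|^4).
\]
Lemma \ref{lem:Temple} and \eqref{e:sup} now give \eqref{e:Bloch} for the lowest eigenvalue and eigenfunction on $W_{\chi_\omega}$. We decrease $c_1$ so that $\lambda(\omega)\in[|\omega|^2/2,2|\omega|^2]$.

If $0<|\omega|\le2c_1$, then $\lambda(\omega)>0$. Hence $\chi_\omega$ is non-trivial and $e_\omega$ has mean zero. It follows that distinct $\omega$ of norm at most $c_1$ have distinct characters and orthogonal $\psi_\omega$. In particular there are at most $n$ of them, and $\Lambda^+$ is a lattice.

Conversely, let $f\in W_\chi$ be a unit eigenfunction with eigenvalue $\lambda\le n^{-2\eps}$. Since $|f|\in W_1$, \eqref{e:sup} gives $|f|=1+O(\sqrt\lambda)$. The function $\omega'(x,y)=\arg(f(y)/f(x))$ is antisymmetric, invariant and $O(\sqrt\lambda)$, and its sums along closed paths lie in $2\pi\Z$. Subtract from $\omega'$ its orthogonal projection onto the gradients of real functions in $W_1$, and call the result $\omega$. The divergence of $\omega$ lies in $W_1$ and is orthogonal to $W_1$, so it vanishes. Thus $\omega\in\Lambda^+$ and $|\omega|\le C\sqrt\lambda$. Also $f/e_\omega\in W_1$, so $\chi=\chi_\omega$ and $f$ is a multiple of $\psi_\omega$.

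\emph{Step 3. Reduction to rank two.} Let $\mu_1\le\mu_2\le\cdots$ be the successive minima of $\Lambda^+$, taken to be infinite beyond its rank. Let $\Lambda$ be the intersection of $\Lambda^+$ with the span of independent vectors of lengths $\mu_1$ and $\mu_2$. If the rank is at most two, let $\Lambda=\Lambda^+$. The points of $\Lambda^+\setminus\Lambda$ have norm at least $\mu_3$.

By the geometry of numbers, the number of points of $\Lambda^+$ of norm at most $\rho$ is comparable to $\prod_i\max\{1,\rho/\mu_i\}$, with constants depending only on the rank. At $\rho=c_1$ this number is at most $n$. So for $\mu_3\le\rho\le c_1$ it is at most $Cn\rho^3$. Hence $\Lambda^+\setminus\Lambda$ accounts for at most $Cn\lambda^{3/2}$ eigenvalues in $[0,\lambda]$. With Steps 1 and 2, this proves (ii).
\end{proof}

\subsubsection{Subcriticality and the limit}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
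Let $\omega_i$ be a basis of $\Lambda$ whose lengths are the successive minima $\mu_i$. In rank two the angle between the basis vectors lies in $[\pi/3,2\pi/3]$, so the covolume $v$ is comparable to $\mu_1\mu_2$. In lower rank put $v=\infty$. Lemma \ref{lem:apriori}(i) gives $\mu_1>\rho_0:=c\tau^{-1/2}$. In particular $\theta:=\pi/(v\tau)$ is bounded.

We begin with (iv). Let $n^{3\eps}\le r\le3\tau$. Eigenvalues above $n^{-2\eps}$ contribute $o(1)$ to $\alpha_r$. Those counted in Lemma \ref{lem:lattice}(ii) contribute at most $Cn^{1-\eps}=o(\tau)$. For each of the others, replacing $\lambda(\omega)$ by $|\omega|^2$ changes $e^{-r\lambda}/\lambda$ by $O(1)$, and there are $o(\tau)$ of them by Lemma \ref{lem:apriori}(i). Lattice points with $|\omega|^2\ge n^{-2\eps}/2$ contribute $o(1)$ to the sum below. So
\[
 \alpha_r=\sum_{\omega\in\Lambda\setminus\{0\}}F(|\omega|)+o(\tau),\qquad F(\rho)=e^{-r\rho^2}/\rho^2 .
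\]

The number of non-zero points of $\Lambda$ of norm at most $\rho$ is $\pi\rho^2/v+O(\rho/\mu_1)$. For $\rho\ge\mu_2$ this follows by comparing areas. For $\rho<\mu_2$ both the count and the main term are $O(\rho/\mu_1)$. Since $|F'(\rho)|\le C\rho^{-3}$, integration by parts gives
\[
 \alpha_r=\frac\pi v\int_{\rho_0}^\infty\rho^2|F'(\rho)|\,d\rho+O(\tau)=\theta\tau\log(\tau/r)+O(\tau),
\]
which is \eqref{e:log}. Now take $r=n^{3\eps}$, and use $\alpha_r\le\alpha_1\le(1-c_0)\tau\log n$. Since $\log\tau\sim\log n$,
\[
 \limsup\theta\le\frac{1-c_0}{1-3\eps}\le1-\frac{7c_0}{10}.
\]
This proves (iv).

Pass to a subsequence along which $\tau\mu_1^2$ and $\tau\mu_2^2$ converge in $(0,\infty]$, and the angle, if defined, converges. Let $d_*$ be the number of finite limits. For $k\in\Z^{d_*}$ put $\omega(k)=\sum_ik_i\omega_i$. Then $\tau|\omega(k)|^2/2$ converges to a positive definite quadratic form $Q(k)$.

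Let $\T=(\R/2\pi\Z)^{d_*}$, with the flat metric in which $e^{ik\cdot u}$ has Laplace eigenvalue $Q(k)$. If $d_*=2$, its area is
\[
 \frac{4\pi^2}{\sqrt{\det Q}}=\lim\frac{8\pi^2}{v\tau}=8\pi\lim\theta<8\pi .
\]
So $\T$ is admissible. Define $\Theta x=(\arg e_{\omega_i}(x))_{i\le d_*}$, so that $e_{\omega(k)}=e^{ik\cdot\Theta}$.

The eigenvalues in Lemma \ref{lem:lattice}(ii) are at least $cn^{-2/3}$. Points of $\Lambda$ other than the $\omega(k)$ have norm at least $\mu_{d_*+1}$. Hence, for fixed $R$ and large $n$, every eigenvalue below $R/\tau$ is some $\lambda(\omega(k))$. This proves (i).

Part (iii) follows from Lemma \ref{lem:lattice}(i), the identity $K_n\psi_\omega=2\psi_\omega/(\tau\lambda(\omega))$ for $\omega\ne0$, and the bound $\|K_nf\|_\infty\le C\|f\|$ from Lemma \ref{lem:apriori}(iii). By Weyl's criterion, $\Theta x$ is then asymptotically uniform.

For (ii), fix $R\ge1$ that is not a value of $Q$. Split the spectral expansion of $K_n$ at $\tau\lambda_j/2=R$. By \eqref{e:Bloch} the lower part is
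\[
 \sum_{0<Q(k)\le R}\frac{e^{ik\cdot(\Theta x-\Theta y)}}{Q(k)}+o(1),
\]
and this sum is a partial Fourier sum of $K$. The upper part has mean square at most $CR^{-1/2}$ by Lemma \ref{lem:apriori}(iii). The Fourier series of $K$ converges in $L^2$, so letting $R\to\infty$ proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:avoid}}

\begin{proof}
Let $\cH$ be the operator $L+V/\alpha$ on $G\setminus S$, with zero boundary values on $S$. By the Feynman--Kac formula, the expectation equals $\ip{e^{-t_s\cH}\mathbf 1_{S^c}}{\mathbf 1_{S^c}}$. By the min--max principle, the second eigenvalue of $\cH$ is at least $\lambda_1-R/\alpha\ge c/\tau$.

We use the trial function
\[
 f=1-\frac1\alpha\Big(gV+\sum_{x\in S}b_xg(x,\cdot)\Big)
 =1-\frac\kappa2\Big(K_nV+\sum_{x\in S}b_xK_n(x,\cdot)\Big),
\]
with the $b_x$ chosen so that $f$ vanishes on $S$. The matrix of these equations is the identity plus $O(\kappa)$, and $\|K_nV\|_\infty\le C$. So they have a solution, and
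\[
 b_x=1-\frac\kappa2\Big(K_nV(x)+\sum_{y\in S\setminus\{x\}}K_n(x,y)\Big)+O(\kappa^2).
\]
The function $f-1$ has mean zero, and $\|f-1\|\le C\kappa$ by Lemma \ref{lem:apriori}(iii).

Put $b=\sum_{x\in S}b_x$. Off $S$ we have $\alpha Lf=b-V$, and hence
\[
 (\alpha\cH-b)f=(V-b)(f-1).
\]
The right side has norm $O(\kappa)$. Taking the inner product with $f$, we see that the Rayleigh quotient $\mu$ of $f$ satisfies
\begin{align*}
 \alpha\mu&=b+\ip V{f-1}+O(\kappa^2)\\
 &=b-\frac\kappa2\Big(\ip V{K_nV}+\sum_{x\in S}K_nV(x)\Big)+O(\kappa^2)
 =k-\kappa\Xi+O(\kappa^2).
\end{align*}
Apply Lemma \ref{lem:Temple} to $\alpha\cH$ and $f/\|f\|$, with $\zeta=C\kappa$ and $\beta=c/\kappa$. The lowest eigenvalue $\lambda$ of $\cH$ satisfies $\alpha\lambda=k-\kappa\Xi+O(\kappa^2)$, and it has a unit eigenfunction within $o(1)$ of the constant $1$. Since $t_s=\alpha(1/\kappa+s)$ and $\Xi$ is bounded,
\[
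 t_s\lambda=k\log n+ks-\Xi+O(\kappa).
\]
The other eigenvalues contribute at most $e^{-ct_s/\tau}\le e^{-c\log^2n}=o(n^{-k})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:close}}

Let $J$ be the largest integer with $r_J\ge2n^{3\eps}$. Then $J\kappa\le1$, and at most $ne^{-J}\le n^{4\eps}$ vertices are $J$-close to $x$. For $1\le j\le J$ we observe the walk near $x$ through the weight $w_j=np_{r_j}(x,\cdot)$, which has mean one. Put $\sigma_j=\theta j\kappa$. By \eqref{e:log},
\begin{equation}\label{e:w}
 gw_j=g_{r_j}(x,\cdot),\qquad
 \frac{gw_j(x)}\alpha=\sigma_j+O(\kappa),\qquad
 \frac{\ip{w_j}{gw_j}}\alpha=\frac{\alpha_{2r_j}}\alpha=\sigma_j+O(\kappa).
\end{equation}
These weights satisfy a Poincar\'e inequality, uniformly in $j$.

\begin{lemma}\label{lem:Poincare}
For $1\le j\le J$ and real $f$, we have $\ip{w_j}{f^2}-\ip{w_j}f^2\le C\tau\,\cE(f)$.
\end{lemma}

\begin{proof}
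Write $r=r_j$ and $w=w_j$. The left side is at most
\[
 2\ip w{(f-P_rf)^2}+2\sum_zp_r(x,z)\big(P_rf(z)-P_rf(x)\big)^2 .
\]
Since $p_t(x,x)$ decreases in $t$, \eqref{e:log} gives
\[
 \|w\|_\infty=np_r(x,x)\le1+\frac2r(\alpha_{r/2}-\alpha_r)\le\frac{C\tau}r .
\]
The spectral theorem gives $\|f-P_rf\|^2\le r\cE(f)$, and this bounds the first term. By \eqref{e:CS},
\[
 \big(P_rf(z)-P_rf(x)\big)^2\le2\cE(f)\big(\alpha_{2r}-g_{2r}(x,z)\big).
\]
So the second term is at most $4\cE(f)(\alpha_{2r}-\alpha_{3r})\le C\tau\cE(f)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:close}]
Put $\eta=c_0/8$ and $a_j=1-\sigma_j-\eta j\kappa$, so that $a_j\ge c_0/4$. Call the scale $j$ \emph{good} if
\[
 \frac1{t_s}\int_0^{t_s}w_j(X_r)\,dr\ge a_j^2,
\]
and \emph{bad} otherwise.

We apply Lemma \ref{lem:DV} three times. Each time we prove a lower bound for $\alpha\cE(f)$ that is at most $2$, for certain $f\ge0$ with $\|f\|=1$. We may therefore assume that $\alpha\cE(f)\le2$. Then $1-\ip f1^2\le\cE(f)/\lambda_1\le C\kappa$. For real $\nu$ with $|\ip\nu1|\le2$, \eqref{e:CS} gives
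\begin{equation}\label{e:dual}
 \alpha\cE(f)\ge2\ip\nu{1-f}-\frac{\ip\nu{g\nu}}\alpha-C\kappa .
\end{equation}

\emph{Case 1. The vertex $x$ is in $U_s$ and the scale $j$ is bad.} Here $f(x)=0$ and $\ip{w_j}{f^2}\le a_j^2$, so $\ip{w_j}f\le a_j$. Take $\nu=(1-\eta\sigma_j)\delta_x+\eta w_j$. Then $\ip\nu{1-f}\ge1+\eta^2j\kappa$. By \eqref{e:w},
\[
 \frac{\ip\nu{g\nu}}\alpha=1-\eta^2\sigma_j^2+\eta^2\sigma_j+O(\kappa)\le1+\eta^2j\kappa+C\kappa .
\]
Hence $\alpha\cE(f)\ge1+\eta^2j\kappa-C\kappa$. The probability of this case is at most $Cn^{-1}e^{-\eta^2j}$.

\emph{Case 2. Two given vertices $x\ne y$ that are not $j$-close are in $U_s$, and the scale $j$ is good.} Here $f(x)=f(y)=0$ and $\ip{w_j}{f^2}\ge a_j^2$. Lemma \ref{lem:Poincare} and $a_j\ge c_0/4$ give $\ip{w_j}f\ge a_j-C\kappa$. Take $\nu=\delta_x+\delta_y-w_j$. Then $\ip\nu{1-f}\ge2-\sigma_j-\eta j\kappa-C\kappa$. By \eqref{e:w} and \eqref{e:notclose},
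\[
 \frac{\ip\nu{g\nu}}\alpha=2-\sigma_j+\frac2\alpha\big(g(x,y)-g_{r_j}(x,y)\big)+O(\kappa)=2-\sigma_j+O(\kappa).
\]
Hence $\alpha\cE(f)\ge2-(\theta+2\eta)j\kappa-C\kappa$. Since $\theta+2\eta\le1-c_0/4$, the probability of this case is at most $Cn^{-2}e^{(1-c_0/4)j}$.

\emph{Case 3. Two given vertices $x\ne y$ are in $U_s$.} Take $\nu=(\delta_x+\delta_y)/(2-c_0)$. By Lemma \ref{lem:apriori}(ii), $\alpha\cE(f)\ge2/(2-c_0)-C\kappa$. The probability of this case is at most $Cn^{-1-c_0/2}$.

A vertex $y$ that is $m$-close to $x$ is either $J$-close, or is $(j-1)$-close but not $j$-close for some $m<j\le J$. For each $j$ there are at most $ne^{1-j}$ vertices of the second kind. We use Case 3 for the first kind, and Cases 1 and 2 for the second. The event in Case 1 does not depend on $y$, so it is counted once per scale. The probability in the proposition is thus at most
\[
 Cn^{4\eps-1-c_0/2}+\frac Cn\sum_{j>m}\big(e^{-\eta^2j}+e^{-c_0j/4}\big).
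\]
Since $4\eps<c_0/2$, this is the required bound.
\end{proof}

\subsection{Proof of Proposition \ref{prop:last}}

\begin{proof}
Put $b=\tau(\log n)^{1/2}$, so that $\tau\ll b_0\ll b\ll\alpha$. Divide $[0,a\alpha]$ into alternating gaps of length $b_0$ and stretches of length $b$, starting with a gap. There are $\ell=(1+o(1))a\alpha/b$ complete stretches, and the remainder has length at most $2b$.

For $x\in S$ and $\tau\le t\le2b$, we have $|g_t|\le\alpha_\tau\le C\tau$. Since $S$ is $m$-separated,
\[
 n\int_0^t\P_x[X_r\in S]\,dr=\sum_{y\in S}\big(g(x,y)-g_t(x,y)+t\big)=(1+o(1))\alpha .
\]
The stationary walk spends expected time $kt/n$ in $S$ during $[0,t]$, and $k(t+\tau)/n$ during $[0,t+\tau]$. The strong Markov property at $T_S$ therefore gives
\begin{equation}\label{e:stretch}
 (1-o(1))\frac{kt}\alpha\le\P[T_S\le t]\le(1+o(1))\frac{k(t+\tau)}\alpha .
\end{equation}

By Lemma \ref{lem:apriori}(iv), the position at the end of a gap has density $1+o(1)$ with respect to the uniform law, whatever the walk did before the gap. So, conditionally on all earlier stretches, each stretch hits $S$ with probability $(1+o(1))kb/\alpha$. All the stretches avoid $S$ with probability
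\[
 \Big(1-(1+o(1))\frac{kb}\alpha\Big)^\ell=e^{-ka}+o(1).
\]
At times $t\ge b_0$ the density of $X_t$ is at most $2$. By \eqref{e:stretch}, the chance of hitting $S$ in a gap other than the first, or in the remainder, is at most $C(\ell b_0+b)/\alpha=o(1)$.
\end{proof}

\end{document}
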